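\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[mathscr]{euscript}

\newtheorem*{th*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\En{\mathcal E}
\def\LL{\mathcal L}
\def\e{\varepsilon}
\def\vt{\vartheta}

\begin{document}

\title[Insulating Coulomb gases]{On insulating Coulomb gases in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for a planar Coulomb gas to be in the Kosterlitz--Thouless phase, where charges are bound and screening fails. The particles move in the continuum and no symmetry between positive and negative charges is required. For the one-component gas with a uniform background, we deduce that a periodic potential of arbitrarily small amplitude can produce a transition from a conductor to an insulator. For deep periodic potentials, and for dilute gases of charged hard discs, we obtain the insulating phase in the whole predicted range $\beta>4$.
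\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be the square or the triangular lattice with one point per unit area, and let $L\ge 10$ be an integer. We place $N=L^2$ unit charges $x_1,\dots,x_N$ on the torus $\T=\R^2/L\Lambda$, in a uniform neutralizing background. Up to normalization, their renormalized energy in the sense of \cite{SS,GS} is
$$
H_0=\sum_{i<j}g(x_i-x_j),\qquad -\triangle g=2\pi\Big(\delta_0-\frac1N\Big),\qquad \lim_{x\to0}\big(g(x)+\log|x|\big)=0 .
$$
We ask whether such a system conducts at positive temperature. Two definitions are needed.

First, given a bounded $\Lambda$-periodic function $V$ and $\beta>0$, the {\em Coulomb gas in the potential $V$} is the probability measure on $\T^N$ with density proportional to $e^{-\beta H}$, where $H=H_0+\sum_iV(x_i)$.

Second, we say that the gas {\em screens perfectly} if for every real trigonometric polynomial $f$ on $\R^2/\Lambda$
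\begin{equation}\label{cond}
\lim_{L\to\infty}\Var\sum_i f(x_i/L)=\frac1{2\pi\beta}\int_{\R^2/\Lambda}|\nabla f|^2 .
\end{equation}
This is the Stillinger--Lovett sum rule, which says that the dielectric constant is infinite. For the opposite behaviour, fix a smooth radial probability density $\chi$ supported in $B(0,1/8)$, and let $\bar g=\chi*\chi*g$ and $U=\sum_i\bar g(\cdot-x_i)$. The points of $\Lambda_L=\Lambda/L\Lambda$ are called {\em sites}. Given $\delta\in(0,1)$, we call the gas a {\em $\delta$-insulator} if for every smooth $f$
\begin{equation}\label{ins1}
\limsup_{L\to\infty}\Var\sum_i f(x_i/L)\le\frac\delta{2\pi\beta}\int_{\R^2/\Lambda}|\nabla f|^2,
\end{equation}
and if there are $t_0,C>0$ such that for all $L$, all sites $a\ne b$ and all $|t|\le t_0$
\begin{equation}\label{ins2}
1\le \EE\, e^{-\beta t(U(a)-U(b))}\le C|a-b|^{\delta\beta t^2}.
\end{equation}
By \eqref{ins2}, two external charges $\pm t$ placed at $a$ and $b$ have free energy at least $(1-\delta)t^2\log|a-b|-C$. They are thus confined, almost as in the vacuum.

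\begin{rem}
The same words will be used for particles with arbitrary integer charges $q_i$. The $i$-th term in $U$ and in \eqref{ins1} is then multiplied by $q_i$.
\end{rem}

Without a periodic potential the limiting variance is that of \eqref{cond} at every temperature; see the central limit theorems of \cite{LS,BBNY} for the confined gas. Since the Coulomb energy dominates at large scales, a small $V$ might be expected to change nothing. We show that it can change the phase (see Theorem~\ref{ocp} and Proposition~\ref{two}).

\begin{th*}
Let $\Lambda$ be triangular. For any $h>0$ and $\delta\in(0,1)$ there is a smooth $\Lambda$-periodic $V$ with $0\le V\le h$ such that the Coulomb gas in the potential $V$ screens perfectly at $\beta=2$, and is a $\delta$-insulator for every large enough $\beta$.
\end{th*}

Here $V$ is any potential with sufficiently narrow quadratic wells at the points of $\Lambda$. This statement uses the minimality of the triangular lattice for the renormalized energy, for which a computer-assisted proof was recently given in \cite{OAI} (see also \cite{MS}). None of our other results depends on it.

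When the wells are deep, the free charges are rare empty or multiply occupied wells. The argument of Kosterlitz and Thouless \cite{KT} predicts that a dilute system of unit charges binds as soon as $\beta>4$, and we reach this value (see Theorem~\ref{ocp}).

\begin{th*}
Let $V$ be smooth and $\Lambda$-periodic, positive outside $\Lambda$, with a nondegenerate zero on $\Lambda$. For any $\beta_0>4$ and $\delta\in(0,1)$, if $\lambda$ is large enough then the Coulomb gas in the potential $\lambda V$ is a $\delta$-insulator for every $\beta\ge\beta_0$.
\end{th*}

Both results follow from one criterion (Theorem~\ref{main}). It also applies to charged hard discs, the model considered in \cite{KT} (see Theorem~\ref{discs} for more general interactions).

\begin{th*}
Consider finitely many species of hard discs, with arbitrary radii and integer charges. For any $\beta>4$ and $\delta\in(0,1)$, if the activities are small enough then the neutral grand-canonical gas is a $\delta$-insulator, with $t_0=1/2$.
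\end{th*}

The insulating phase was first established by Fr\"ohlich and Spencer \cite{FS}, for gases on a lattice. In that setting the range $\beta>4$ is due to Marchetti and Klein \cite{MK}, and the critical line was studied by Falco \cite{Fa}. Dimock and Hurd \cite{DH} treat $\beta>4$ for the sine-Gordon model with a smooth cut-off. These works concern gases which are symmetric under a change of sign of the charges, and they go through the sine-Gordon transformation. Boursier and Serfaty \cite{BS} work directly with the particles of the symmetric continuum gas, and obtain the free energy and the statistics of multipoles as the cut-off tends to zero. For the one-component gas in a periodic background, the transition was observed numerically in \cite{CHP} and the conducting case $\beta=2$ was solved in \cite{CJB}. We know of no earlier proof of an insulating phase for this gas, or for hard discs.

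The difficulty is to bound the polarization of all the small neutral clusters in the field of a large one. We do so by taking two independent samples and exchanging clusters between them. This gives a system of signs, which is symmetric even when the gas is not. Its energy is the norm of the projection onto gradients of a sum of compactly supported fields, of the kind used in \cite{GS} to bound $\tilde W$, and we perform this projection one scale at a time. Several ingredients are borrowed. The hierarchy of neutral clusters and the counting in Section~\ref{clusters} go back to \cite{FS,MK}, and we extract the clusters as in \cite{DRS}. Duplication and exchange are in the spirit of \cite{Gi,Sh}, and the use of convexity after a Gaussian convolution is in that of \cite{BB}.

We do not prove that the gas freezes when $V=0$. On that problem see \cite{BL}, which concerns the fluid phase.

\section{Some properties of the energy, and a criterion}

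We write $|x-y|$ for the distance on $\T$, $\chi_x=\chi(\cdot-x)$, $\|\cdot\|_D$ for the norm of $L^2(D)$ and $\|\cdot\|=\|\cdot\|_\T$. By scaling, $g+\log|x|$ is bounded independently of $L$. A bounded function $\rho$ is {\em neutral} if $\int\rho=0$, and then its energy is $\En(\rho)=\frac12\int\rho\,(g*\rho)$. The following standard facts will be used.

\begin{description}
\item[Projection] If $-\dv j=2\pi\rho$ with $j\in L^2(\T,\R^2)$, then $4\pi\En(\rho)=\|\Gamma j\|^2\le\|j\|^2$, where $\Gamma$ is the orthogonal projection onto gradients.

\item[Local fields] If $\rho$ is neutral and supported in a ball of radius at most $1$, we may take $j$ supported in this ball with $\|j\|\le C\|\rho\|_\infty$. If $\rho$ is neutral and supported in $B(x,3r/4)$, with $r\ge2$ and $\|\rho\|_1+\|\rho\|_\infty\le m$, we may take $\|j\|^2\le Cm^2\log r$, with $j$ supported in $B(x,r)$ provided $r\le L/4$. It suffices to solve the Neumann problem in the ball, or to take $j=\nabla g*\rho$ when $r>L/4$.

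\item[Annuli] If $\rho$ vanishes in $\{r<|y-x|<R\}$, with $R\le L/2$, and has integral $q$ on $B(x,r)$, then this annulus contributes at least $\frac12q^2\log(R/r)$ to $\En(\rho)=\frac1{4\pi}\|\nabla g*\rho\|^2$.

\item[Log-concavity] Marginals of log-concave functions are log-concave. For a probability measure $e^{-W}d\zeta$ on a Euclidean space with $W''\ge c>0$, one has $|\Cov(F,G)|\le c^{-1}\|\nabla F\|_\infty\|\nabla G\|_\infty$. See \cite{BrL} for both.
\end{description}

All our gases will be described by recording the content of the Voronoi cell of each site.

\begin{defi}
A {\em cell model} is given by a measure space $(\Omega,\nu)$ of {\em states}. Each state $s$ has a bounded charge density $\rho^s$ supported in $B(0,1)$, whose integral $q(s)$ is an integer, and an integer {\em mass} $n(s)\ge0$. It is {\em quiet} if $n(s)=0$ and {\em excited} otherwise. For $\omega\in\Omega^{\Lambda_L}$ we let $\rho_p=\rho^{\omega_p}(\cdot-p)$ and $\rho_\omega=\sum_p\rho_p$, and we denote by $S(\omega)$ the set of excited sites. The Gibbs measure is
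$$
d\PP=\frac1Z\,\mathbf 1_{\{\int\rho_\omega=0\}}\,\Phi(\omega)\,e^{-\beta\En(\rho_\omega)}\prod_pd\nu(\omega_p).
$$
Here $\Phi\ge0$ is invariant under the translations of $\Lambda_L$. It is a product, over the connected components of $S(\omega)$, of factors depending only on the component and its states, two sites being adjacent if their distance is at most $2$.
\end{defi}

\begin{thm}\label{main}
Let $\beta_0>4$, $\vt\in(0,1]$ and $\delta\in(0,1)$. There exist $\e,C>0$ with the following property. Assume that $\vt\beta\ge\beta_0$ and that
\begin{itemize}
\item[(H1)] the quiet states have total measure $1$, and their densities are neutral, supported in $B(0,1/4)$ and such that $\sqrt\beta\|\rho^s\|_\infty\le\e$;
\item[(H2)] the excited states satisfy $\sqrt\beta\|\rho^s\|_\infty\le n(s)$, and $\int_{\{n\ge1\}}\e^{-n}\,d\nu\le1$;
\item[(H3)] for every neutral $\omega$ we have $\Phi(\omega)\le\exp\big((1-\vt)\beta\,\En(\sum_{p\in S(\omega)}\rho_p)\big)$.
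\end{itemize}
Then $\EE\, n(\omega_0)^2\le1$, and for every $f\in H^1(\T)$
\begin{equation}\label{var}
\Var\int f\rho_\omega\le\frac\delta{2\pi\beta}\|\nabla f\|^2 .
\end{equation}
Moreover, if $\tau=t(\chi_a-\chi_b)$ for two sites $a\neq b$, with $\beta t^2\le\vt\beta_0/4$, then
\begin{equation}\label{test}
1\le\EE\, e^{-\beta\int\rho_\omega\,(g*\tau)}\le C|a-b|^{\delta\beta t^2}.
\end{equation}
\end{thm}

The proof occupies the next three sections, in which these hypotheses are in force. We fix $\alpha\in(0,1/10)$ and $\kappa$ such that
\begin{equation}\label{alpha}
7\alpha\le\delta\vt,\qquad (1-6\alpha)\frac{\beta_0}2\ge2+4\alpha,\qquad \kappa=\frac{\alpha\vt}{120},
\end{equation}
and we use the sequences
$$
r_i=M^{(1+\alpha)^{i/5}},\qquad m_i=2^{(i+2)^2},\qquad \ell_j=r_{5j},\qquad \Delta_j=\log\frac{\ell_{j+1}}{\ell_j}=\alpha(1+\alpha)^j\log M .
$$
The number $M$ depends only on $\alpha$ and $\kappa$. It is so large that $r_{i+1}\ge100r_i$ and $4^{j+2}\le e^{\alpha\Delta_j}\le\ell_j^\alpha$ for all $i,j\ge0$, and that \eqref{M} below holds. The number $\e$ is chosen last. Constants $C$ may depend on $\beta_0,\vt,\delta$ and $M$, but not on $\e$, $\beta$ or $L$.

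\section{Neutral clusters}\label{clusters}

Let $X$ be a finite family of points of $\T$, each with an integer charge and a mass. A nonempty $B\subset X$ is {\em $i$-removable} from $X$, for the parameters $(r_i,m_i)$, if it has total charge zero and total mass at most $m_i$, and
$$
\diam B\le r_i,\qquad \dist(B,X\setminus B)>r_{i+1}.
$$
Two such sets are equal or disjoint. A {\em cleaning} of $X$ is a sequence $X=X_0\supset X_1\supset\cdots$ such that $X_i\setminus X_{i+1}$ is a union of sets which are $i$-removable from $X_i$. These sets are the {\em clusters of level $i$}. The {\em greedy} cleaning removes at each step all the removable sets. It exhausts $X$ if the total charge is zero.

\begin{lem}\label{greedy}
If $(G_i)$ is the greedy cleaning and $(X_i)$ is any cleaning, then $G_i\subset X_i$ for all $i$.
\end{lem}

\begin{proof}
Assume this holds up to rank $i$, and let $B$ be removed from $X_i$. A greedy cluster of level $i'<i$ lies in $X_{i'}$ and has diameter at most $r_{i'}$. Hence the first cluster of the second cleaning which meets it contains it. It follows that $B\setminus G_i$ is a union of greedy clusters, so that $B\cap G_i$ has charge zero. Thus $B\cap G_i$ is empty or $i$-removable from $G_i$, and $B\cap G_{i+1}=\varnothing$.
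\end{proof}

A single set $S(\omega)$ will always be cleaned with the parameters $(\ell_j,2^j)$. For a pair of neutral configurations $\omega,\omega'$ we form the disjoint union $S(\omega)\sqcup S(\omega')$, reverse the charges of $\omega'$, and clean greedily with the parameters $(r_i,m_i)$. The resulting clusters are called {\em blocks}. The two copies of a site belong to the same block, so we may view blocks as sets of sites. The next lemma says that superposing two configurations creates no large block out of small clusters.

\begin{lem}\label{union}
Let $(X_j)$ and $(X_j')$ be any cleanings of $S(\omega)$ and $S(\omega')$. Then every point of a block of level $i\ge5j-1$ is within distance $\ell_j$ of $X_j\cup X'_j$.
\end{lem}

\begin{proof}
Let $W_j=X_j\sqcup X_j'$ and $a_j=2^{j(j+3)/2}$. By Lemma~\ref{greedy} it is enough to construct a cleaning $(Z_i)$ of $W_0$, with $Z_{5j-1}=Z_{5j}$, which has the following property. The set $Z_{5j}$ consists of $W_j$ and of whole clusters of $\omega$ or $\omega'$, each {\em attached} to some $x\in W_j$. The clusters attached to $x$ lie in $B(x,\ell_j)$ and have, together with $x$, a mass at most $a_j$ times that of $x$.

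This holds for $j=0$. Assume it for $j$ and let $i=5j$. For a cluster $A$ of level $j$, of $\omega$ or of $\omega'$, let $\hat A$ be $A$ with all that is attached to it. Then $\hat A$ has charge zero, diameter at most $3\ell_j$ and mass at most $a_j2^j\le m_i/2$. We pair two clusters of level $j$ if their distance is at most $2r_{i+2}$. Those of the same configuration are more than $\ell_{j+1}=r_{i+5}$ apart, so each cluster has at most one partner. We call a pair, or an unpaired cluster, {\em free} if its distance to $W_{j+1}$ exceeds $\ell_{j+1}/4$.

If $A$ is unpaired and free we remove $\hat A$ at step $i+1$. This is allowed since $3\ell_j\le r_{i+1}$ and the distance from $\hat A$ to the rest is at least $2r_{i+2}-2\ell_j>r_{i+2}$. If $A,A'$ is a free pair we remove $\hat A\cup\hat A'$ at step $i+3$. Its diameter is at most $2r_{i+2}+4\ell_j\le r_{i+3}$ and its distance to the rest is at least $\ell_{j+1}/4-2\ell_j>r_{i+4}$.

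Each remaining pair or cluster is attached, with all it carries, to a nearest $x\in W_{j+1}$. It then lies in $B(x,\ell_{j+1}/3)$, so $x$ receives at most one set $\hat A$ from each configuration. Since $x$ has mass at least $1$ and $a_j(1+2^{j+1})\le a_{j+1}$, the property holds for $j+1$.
\end{proof}

Now let $a,b$ be two sites, possibly equal, which we call {\em marks}, and let $\omega$ be neutral. Starting from $K_0=S(\omega)\cup\{a,b\}$, we remove at step $j$ all the $j$-removable sets which contain no mark. What is never removed is the {\em core} $K=\bigcap K_j$. It has charge zero, and we denote its mass by $n$. Since $K_j\setminus K$ consists of clusters of level at least $j$,
\begin{equation}\label{far}
\dist(K_j\setminus K,K)>\ell_{j+1}\quad\text{for all }j.
\end{equation}
In particular {\em no subset of $K$ without marks is $j$-removable from $K$}, for any $j$, since it would have been removed from $K_j$.

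For any set of sites $K\supset\{a,b\}$, the {\em $j$-components} are the connected components obtained by joining points at distance at most $\ell_j$. We let $N_j$ be the number of those which contain no mark, and
$$
\LL(K)=\sum_{j\ge0}\Delta_jN_j .
$$
This quantity controls both the entropy and the energy of a core.

\begin{lem}\label{entropy}
The sum of $e^{-(2+\alpha)\LL(K)}$ over the sets $K$ with $k$ unmarked points is at most $C^{k+1}$. If $a=b$, such a set satisfies $\diam K\le(2M)^ke^{\LL(K)}$.
\end{lem}

\begin{proof}
Identify $a$ and $b$ and take a minimal spanning tree of $K$. This gives a forest rooted at the marks, with $k$ edges, of which exactly $N_j$ are longer than $\ell_j$. Hence the product of the lengths of the edges is at most $M^ke^{\LL(K)}$. The bound on the diameter follows, since all lengths are at least $1$. There are at most $4^{k+1}$ shapes for the forest, and $K$ is determined by the shape and by the edge vectors. As $\sum_{p\in\Lambda\setminus\{0\}}|p|^{-2-\alpha}<\infty$, the lemma is proved.
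\end{proof}

When $a=b$ we always take external charges equal to zero, and omit the terms containing $|a-b|$.

\begin{lem}\label{energy}
Let $K$ be a core, and $\rho_K$ be the sum of $\rho_p$ over its excited sites. If $\beta'\ge\beta_0$ and $s=\beta't'^2\le\beta_0/4$, then
$$
\beta'\En\big(\rho_K+t'(\chi_a-\chi_b)\big)\ge(1-5\alpha)\Big(\frac{\beta_0}2\LL(K)+s\log|a-b|\Big)-C(n+1).
$$
\end{lem}

\begin{proof}
Call a $j$-component {\em good} if it is also a $(j+2)$-component, is different from $K$, and has mass at most $2^j$. Its diameter is then at most $(2^j+1)\ell_j\le\ell_{j+1}$, and its distance to the rest of $K$ exceeds $\ell_{j+2}$. Around one of its points we draw the annulus with radii $2^{j+2}\ell_j$ and $\ell_{j+1}/2$, which is embedded since $\ell_{j+2}<L$. On this annulus the distance to $K$ lies between $\ell_j$ and $\ell_{j+1}/2$. The annuli obtained for all $j$ and all good components are therefore disjoint and carry no charge. If $q$ denotes the enclosed charge, the left-hand side in the lemma is at least
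\begin{equation}\label{ann}
\frac{1-\alpha}2\sum_j\Delta_j\sum_{\text{good}}\beta'q^2 .
\end{equation}
A good component without marks has $|q|\ge1$, for otherwise it would be $(j+1)$-removable. If it contains exactly one mark then $|q|\ge|t'|$, because $|t'|\le1/2$.

Let $J$ be the first index with $\ell_{J+3}>|a-b|$. We claim that
\begin{equation}\label{count}
\sum_{\text{good}}\beta'q^2\ge\beta_0N_j+2s\mathbf 1_{\{j<J\}}-\beta_0\big(2(N_j-N_{j+2})+2^{1-j}n\big).
\end{equation}
Indeed, at most $2^{-j}n$ components have mass larger than $2^j$. Counting inside each $(j+2)$-component, we see that at most $2(N_j-N_{j+2})$ unmarked $j$-components fail to be $(j+2)$-components. This proves \eqref{count} for $j\ge J$. If $a$ and $b$ lie in different $(j+2)$-components, the same count holds with the two marked components included, and \eqref{count} follows again. In the remaining case, $j<J$ and a chain of $K$ with steps at most $\ell_{j+2}$ joins $a$ to $b$. Then $n+1\ge\ell_{j+3}/\ell_{j+2}$, so that $2s\le\beta_02^{-j}n$ and the marked components are not needed.

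Since $N_j\le n$ and $\Delta_j-\Delta_{j-2}\le2\alpha\Delta_j$, we have
$$
\sum_j\Delta_j(N_j-N_{j+2})\le2\alpha\LL(K)+Cn,\qquad\sum_j2^{-j}\Delta_j\le C .
$$
Moreover $\sum_{j<J}\Delta_j\ge(1-3\alpha)\log|a-b|-\log M$. Inserting \eqref{count} in \eqref{ann} concludes the proof.
\end{proof}

\section{Exchanging clusters between two samples}

For $f\in H^1(\T)$ we let $Y_f(\omega)=\sqrt{\pi\beta}\int f\rho_\omega$.

\begin{pro}\label{exchange}
Let $\omega,\omega'$ be independent with law $\PP$. There is a $\sigma$-algebra $\mathscr G$ and, for each $f$, a $\mathscr G$-measurable variable $\mathsf K_f$ such that for all real $s$
\begin{equation}\label{subg}
\EE\big[e^{s(Y_f(\omega)-Y_f(\omega'))}\,\big|\,\mathscr G\big]\le e^{s^2\mathsf K_f/2}.
\end{equation}
Moreover, for any cleanings $(X_j)$ and $(X_j')$ of $S(\omega)$ and $S(\omega')$,
\begin{equation}\label{Kf}
\mathsf K_f\le\kappa\|\nabla f\|^2+\sum_j\ell_j^\alpha\|\nabla f\|_{O_j}^2,
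\end{equation}
where $O_j$ is the union of those balls $B(x,\ell_{j+1}/2)$, $x\in X_j\cup X_j'$, in which $f$ is not harmonic.
\end{pro}

The important point is that a cluster, however large, plays no role in \eqref{Kf} if $f$ is harmonic around it. We set up some notation and prove two lemmas.

Fix $\omega$ and $\omega'$. Each site which is quiet in both is declared a block of level $-1$, so that the blocks form a partition of $\Lambda_L$. For a block $B$, the function $\rho_B=\sum_{p\in B}(\rho_p-\rho'_p)$ is neutral.

We give each block a {\em territory} $T_B$, by induction on the level. At level $-1$ it is $B(p,1/4)$. At level $i\ge0$ we pick $x_B\in B$ and let $s_k=2\cdot10^kr_i$ for $0\le k\le k_i$, where $k_i$ is the last index with $s_k\le r_{i+1}/10$. We let $D_k$ be the union of $B(x_B,s_k)$ and of the territories of lower level which meet this ball, except that $D_k=\T$ if $s_k>L/4$. Finally $T_B=D_{k_i}$.

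By induction, the territories of level less than $i$ have diameter at most $r_i$. Thus $D_k\subset B(x_B,3s_k/2)$ unless $D_k=\T$, and in all cases $T_B\subset B(x_B,r_{i+1}/2)$. It follows that territories of the same level are disjoint, and that a territory of lower level is either contained in $D_k$ or disjoint from it. Also, a territory of level $i\ge0$ does not meet the support of $\rho_{B'}$ if $B'$ has a higher level.

We choose local fields $P_B$ with $-\dv P_B=\sqrt{\pi\beta}\,\rho_B$. At level $-1$, $P_B$ is supported in $T_B$ and $\|P_B\|^2\le C\e^2\le\kappa/2$. At level $i\ge0$, it is supported in $D_0$ and $\|P_B\|^2\le b_i:=C_0m_i^2\log r_i$, with $C_0$ universal. We define
$$
\Theta_0=1,\qquad A_i=8b_i\Theta_i,\qquad\Theta_{i+1}=\Theta_i+A_i,\qquad\kappa_i=\frac\kappa2+\sum_{0\le i'\le i}4^{-k_{i'}}A_{i'}.
$$
Then $\log\Theta_{i+1}=O\big((i+1)^3+(i+1)\log\log M\big)$, while $\log r_i$ and $k_i$ are at least $c(\alpha)(1+\alpha)^{i/5}\log M$ for large $M$. We may therefore choose $M$ so that
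\begin{equation}\label{M}
\kappa_i\le\kappa,\qquad\Theta_{5j+4}\le\ell_j^\alpha\qquad\text{for all }i,j .
\end{equation}

For an open set $D$, let $\mathscr N_D$ be the space of divergence-free fields in $L^2(\T,\R^2)$ which vanish outside $D$, and let $Q_D$ be the orthogonal projection onto $\mathscr N_D^\perp$. Note that $Q_\T=\Gamma$ and $\|Q_Dv\|_D\le\|v\|_D$. Given a family of blocks whose fields are supported in $D$, we write $P_\sigma=\sum\sigma_BP_B$ for $\sigma_B=\pm1$ and define the {\em pressure} of the family in $D$ by
$$
F(\phi)=\log\sum_\sigma\exp\Big(\langle P_\sigma,Q_D\phi\rangle-\frac12\|Q_DP_\sigma\|^2\Big),\qquad\phi\in L^2(\T,\R^2).
$$
We also allow some of the signs to be frozen. The function $F$ is smooth and convex. We say that it is {\em $c$-controlled} by a set $\mathscr B$ of blocks if for all $\phi$ and $v$
\begin{equation}\label{control}
F''(\phi)[v,v]\le c\|v\|_D^2+\sum_{B\in\mathscr B}A_{i(B)}\,d_B(v)^2 .
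\end{equation}
Here $i(B)$ is the level, $A_{-1}=0$, and $d_B(v)$ is the distance in $L^2(T_B)$ from $v$ to the fields which are divergence-free in $T_B$.

\begin{lem}\label{glue}
Let $F_1,\dots,F_m$ be pressures in disjoint open subsets of $D$, let $\Psi$ be their sum, and let $F$ be the pressure of the union of the families in $D$. Then
\begin{equation}\label{HS}
e^{F(\phi)}=\EE_\zeta\, e^{\Psi(Q_D\phi+\zeta)},
\end{equation}
where $\zeta$ is a standard Gaussian vector in a finite dimensional subspace of $\mathscr N_D$. This subspace does not depend on the values of the frozen signs. If $c<1$ and each $F_l$ is $c$-controlled by $\mathscr B_l$, these sets being disjoint, then $F$ is $c$-controlled by $\bigcup\mathscr B_l$.
\end{lem}

\begin{proof}
Let $\mathscr N'\subset\mathscr N_D$ be the orthogonal sum of the spaces $\mathscr N$ of the $m$ subsets. Let $Q'$ and $\Pi$ be the projections onto $\mathscr N'^\perp$ and $\mathscr N_D\cap\mathscr N'^\perp$, so that $Q'=Q_D+\Pi$. The supports being disjoint, $\Psi$ is given by the same formula as $F$ with $Q'$ in place of $Q_D$. We take $\zeta$ in the span of the fields $\Pi P_B$. Then $\EE_\zeta e^{\langle P_\sigma,\zeta\rangle}=e^{\|\Pi P_\sigma\|^2/2}$, which gives \eqref{HS}.

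Let $\mathsf K(v)$ be the right-hand side of \eqref{control} for $\bigcup\mathscr B_l$, and $v'=Q_Dv$. If $w\in\mathscr N_D$ then $w\perp v'$ and $d_B(v'+w)=d_B(v)$, hence
$$
\Psi''[v'+w,v'+w]\le\mathsf K(v)+c\|w\|^2 .
$$
Therefore $(s,\zeta)\mapsto\frac12\|\zeta\|^2+\frac12s^2\mathsf K(v)-\Psi(Q_D\phi+sv'+\zeta)$ is convex. Integrating in $\zeta$ and using log-concavity, we find that $\frac12s^2\mathsf K(v)-F(\phi+sv)$ is convex in $s$.
\end{proof}

\begin{lem}\label{step}
Let $B$ be a block of level $i$. Let $\mathscr B$ consist of $B$ and of the blocks of lower level whose territories lie in $T_B$. Then the pressure of $\mathscr B$ in $T_B$ is $\kappa_i$-controlled by $\mathscr B$.
\end{lem}

\begin{proof}
For $i=-1$ this follows from $\|P_B\|^2\le\kappa/2$. We assume it for all levels less than $i\ge0$. Let $G_k$ be the pressure in $D_k$ of the blocks of lower level whose territories lie in $D_k$. By Lemma~\ref{glue}, applied to the maximal ones among these territories, $G_k$ is $\kappa_{i-1}$-controlled by these blocks. In particular
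\begin{equation}\label{hess}
G_k''[v,v]\le\Theta_i\|v\|_{D_k}^2\ \text{ for all }v,\qquad G_k''[P_B,P_B]\le\kappa\|P_B\|^2,
\end{equation}
the second bound because $P_B$ is divergence-free in the territories of levels $0,\dots,i-1$. Adding $B$ with its sign frozen, we get the pressures
$$
F_k^\pm(\phi)=G_k(\phi\mp P_B)\pm\langle P_B,Q_{D_k}\phi\rangle-\tfrac12\|Q_{D_k}P_B\|^2 ,
$$
which are controlled in the same way as $G_k$. Let $R_k=F_k^+-F_k^-$. From \eqref{hess} and the Cauchy--Schwarz inequality for the nonnegative form $G_k''$, we have for all $\phi$ and $v$
\begin{equation}\label{crude}
|\partial_vR_k(\phi)|\le2\big(1+\sqrt{\kappa\Theta_i}\big)\|P_B\|\,\|v\|_{D_k}\le\sqrt{2A_i}\,\|v\|_{D_k}.
\end{equation}
Let $c_k$ be the best constant in \eqref{crude} when $v$ is required to be divergence-free in $D_k$.

\medskip
\noindent{\bf Claim:} $c_{k+1}\le c_k/2$.
\medskip

Let $v$ be divergence-free in $D=D_{k+1}$, with $\|v\|_D=1$, and let $v'=Q_Dv$. If $D=\T$ then $v'=0$ and $c_{k+1}=0$. Otherwise $v'$ is divergence-free in $D$, and it is also curl-free there, being orthogonal to $\mathscr N_D$. Thus $|v'|^2$ is subharmonic in $B(x_B,10s_k)$, and since $D_k\subset B(x_B,3s_k/2)$ we obtain $\|v'\|_{D_k}\le3/20$.

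Formula \eqref{HS} expresses $F^\pm_{k+1}$ in terms of $\Psi^\pm$, the sum of $F_k^\pm$ and of the pressures of the maximal territories of lower level in $D\setminus D_k$. For $0\le s\le1$ let $\Psi_s=\Psi^-+sR_k$, which is a convex combination of $\Psi^-$ and $\Psi^+$. Let $\EE_s$ and $\Cov_s$ refer to the law of $\zeta$ weighted by $e^{\Psi_s(Q_D\phi+\zeta)}$. Differentiating in $s$ we find
$$
\partial_vR_{k+1}(\phi)=\int_0^1\Big(\EE_s[\partial_{v'}R_k]+\Cov_s(R_k,\partial_{v'}\Psi_s)\Big)\,ds .
$$
The first term is at most $3c_k/20$ in absolute value. On fields which are divergence-free in $D$ we have $0\le\Psi_s''\le\kappa\|\cdot\|_D^2$. Hence the weighted law is of the form $e^{-W}$ with $W''\ge1-\kappa$, and $\partial_{v'}\Psi_s$ is $\kappa$-Lipschitz in $\zeta$. As $R_k$ is $c_k$-Lipschitz in $\zeta$, the covariance is at most $c_k\kappa/(1-\kappa)\le c_k/3$ in absolute value. The claim is proved.

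Now take $k=k_i$, so that $c_k\le2^{-k_i}\sqrt{2A_i}$. Splitting $v$ in $L^2(T_B)$ into a divergence-free part and an orthogonal remainder, and using \eqref{crude} for the latter, we get
$$
\tfrac14|\partial_vR_k|^2\le4^{-k_i}A_i\|v\|^2_{T_B}+A_id_B(v)^2 .
$$
The pressure of $\mathscr B$ is $\log(e^{F_k^+}+e^{F_k^-})$. Its second derivative in the direction $v$ is at most $\max_\pm(F_k^\pm)''[v,v]+\frac14|\partial_vR_k|^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exchange}]
Let us exchange the states of $\omega$ and $\omega'$ on some of the blocks. This does not change the blocks or their levels. Indeed, assume that the steps before step $i$ of the greedy cleaning are unchanged. A set satisfying the conditions of step $i$ on diameter, distance and mass, which are insensitive to the exchange, is contained in a single block. Its charge can thus only change sign, and step $i$ is unchanged too.

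The exchange preserves the product measure, the neutrality of each configuration and the sum $\rho_\omega+\rho_{\omega'}$. It also preserves $\Phi(\omega)\Phi(\omega')$, because distinct blocks of nonnegative level are more than $r_1>2$ apart. We let $\mathscr G$ be the $\sigma$-algebra of the events which are invariant under exchanges. Since
$$
\En(\rho_\omega)+\En(\rho_{\omega'})=\tfrac12\En(\rho_\omega+\rho_{\omega'})+\tfrac12\En(\rho_\omega-\rho_{\omega'}),
$$
the pair is described, conditionally on $\mathscr G$, by signs $\sigma_B$ with law proportional to $\exp(-\frac12\|\Gamma P_\sigma\|^2)$. Moreover $Y_f(\omega)-Y_f(\omega')=\langle P_\sigma,\nabla f\rangle$. The left-hand side of \eqref{subg} is therefore $e^{F(s\nabla f)-F(0)}$, where $F$ is the pressure of all the blocks in $\T$. This function is even, and it is $\kappa$-controlled by Lemmas~\ref{glue} and~\ref{step}. Thus \eqref{subg} holds with
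$$
\mathsf K_f=\kappa\|\nabla f\|^2+\sum_BA_{i(B)}d_B(\nabla f)^2 .
$$

Finally let $B$ have level $i\ge0$, with $5j-1\le i\le5j+3$. By Lemma~\ref{union}, $T_B\subset B(x,\ell_{j+1}/2)$ for some $x\in X_j\cup X_j'$. Hence $d_B(\nabla f)=0$ unless $T_B\subset O_j$. Territories of the same level are disjoint, and the sum of $A_i$ over these levels is at most $\ell_j^\alpha$ by \eqref{M}. This proves \eqref{Kf}.
\end{proof}

\section{Proof of the criterion}

Let $(G_j)$ be the greedy cleaning of $S(\omega)$, and
$$
p_j=\PP\big(\dist(0,G_j)\le\ell_{j+1}\big),\qquad\Sigma=\sum_{j\ge0}\ell_j^\alpha p_j .
$$
We will work under the assumption $\Sigma\le\kappa$, show that it improves itself, and conclude by continuity. We say that $\omega$ {\em avoids} a set of sites $K$ if $S(\omega)$ has a cleaning $(X_j)$ with $\dist(X_j,K)>\ell_{j+1}$ for all $j$.

\begin{lem}\label{conc}
Assume $\Sigma\le\kappa$. Then $\EE\, n(\omega_0)^2\le1$ and $\Var Y_f\le2\kappa\|\nabla f\|^2$. If $\mu$ is neutral and supported within distance $1$ of $K$, then
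$$
\EE\Big[\mathbf 1_{\{\omega\text{ avoids }K\}}\,e^{-\beta\int\rho_\omega\,(g*\mu)}\Big]\le C\exp\big(20\kappa\beta\En(\mu)+C\sqrt\beta\|\mu\|_1\big).
$$
\end{lem}

\begin{proof}
A site in a cluster of level $j$ has mass at most $2^j$, so $\EE\, n(\omega_0)^2\le\sum4^jp_j\le\Sigma$. Let
$$
I_f(\omega)=\sum_j\ell_j^\alpha\int_{\{\dist(\cdot,G_j)<\ell_{j+1}/2\}}|\nabla f|^2 .
$$
By translation invariance $\EE I_f\le\kappa\|\nabla f\|^2$. Expanding \eqref{subg} at $s=0$ and using \eqref{Kf}, we get $2\Var Y_f\le\EE\mathsf K_f\le3\kappa\|\nabla f\|^2$.

Now take $f=-\sqrt{\beta/\pi}\,g*\mu$, so that $Y_f=-\beta\int\rho_\omega(g*\mu)$ and $\|\nabla f\|^2=4\beta\En(\mu)$. The function $\EE\rho_\omega$ is $\Lambda$-periodic, neutral and bounded by $C/\sqrt\beta$. Its potential is thus bounded by $C/\sqrt\beta$, and $|\EE Y_f|\le C\sqrt\beta\|\mu\|_1$. By the inequalities of Markov and Chebyshev, with probability at least $1/2$ the second sample satisfies
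$$
I_f(\omega')\le4\kappa\|\nabla f\|^2,\qquad Y_f(\omega')-\EE Y_f\le2\sqrt{\Var Y_f}\le1+2\kappa\|\nabla f\|^2 .
$$
If in addition $\omega$ avoids $K$, then $f$ is harmonic in all the balls centered on $X_j$, and \eqref{Kf} gives $\mathsf K_f\le5\kappa\|\nabla f\|^2$. On the other hand, by \eqref{subg},
$$
\EE\big[\mathbf 1_{\{\mathsf K_f\le5\kappa\|\nabla f\|^2\}}\,e^{Y_f(\omega)-Y_f(\omega')}\big]\le e^{\frac52\kappa\|\nabla f\|^2}.
$$
The two samples being independent, the expectation in the lemma is at most $2\exp(\EE Y_f+1+5\kappa\|\nabla f\|^2)$.
\end{proof}

We describe the core of $\omega$ by the set $K$, the subset $K^*$ of its excited sites, which contains $K\setminus\{a,b\}$, and the states $\xi$ on $K^*$.

\begin{lem}\label{peierls}
Assume $\Sigma\le\kappa$, and let $\tau$ be as in Theorem~\ref{main}, or $\tau=0$ if $a=b$. For any function $\psi\ge0$ of $(K,K^*,\xi)$,
$$
\EE\big[\psi\,e^{-\beta\int\rho_\omega(g*\tau)}\big]\le|a-b|^{\delta\beta t^2}\sum_{K,K^*}\int\psi\,C^{n+1}e^{-(2+4\alpha)\LL(K)}\prod_{p\in K^*}d\nu(\xi_p).
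$$
\end{lem}

\begin{proof}
Fix a possible value of $(K,K^*,\xi)$. We replace $\xi$ by quiet states, over which we integrate; by (H1) this multiplies the integral by $1$. Let $\bar\omega$ be the new configuration, $\bar U=g*\rho_{\bar\omega}$, and $\rho_0$ be the sum of the densities of the new quiet states. Then $\bar\omega$ is neutral, it avoids $K$ by \eqref{far}, and $\rho_\omega=\rho_{\bar\omega}+\rho_K-\rho_0$. By (H3) and the product form of $\Phi$, the ratio of $\Phi(\omega)e^{-\beta\En(\rho_\omega)-\beta\int\rho_\omega(g*\tau)}$ to $\Phi(\bar\omega)e^{-\beta\En(\rho_{\bar\omega})}$ is at most
\begin{equation}\label{ratio}
\exp\beta\Big((1-\vt)\En(\rho_K)+\En(\tau)-\En(\rho_K+\tau-\rho_0)-\int\bar U(\rho_K+\tau-\rho_0)\Big).
\end{equation}

Since $\rho_0$ depends on $\bar\omega$, we first replace it by a charge which does not. Near $p\in K^*$ the configuration $\bar\omega$ is quiet, so $|\triangle\bar U|$ and $|\bar U-\chi*\bar U|$ are at most $C/\sqrt\beta$. By (H1) the contribution of $p$ to $\beta\int\bar U\rho_0$ is at most the average of $\sqrt\beta|\bar U(y)-\bar U(p)|$ over $y\in B(p,1/4)$, hence at most that of $C+\sqrt\beta|\int\bar U(\chi_y-\chi_p)|$. By Jensen's inequality,
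$$
e^{\beta\int\bar U\rho_0}\le C^n\,\EE_\gamma\, e^{-\beta\int\bar U\gamma},\qquad\gamma=\beta^{-1/2}\sum_{p\in K^*}\pm(\chi_{y_p}-\chi_p),
$$
where the signs and the points $y_p\in B(p,1/4)$ are uniform and independent. Using local fields, $\beta\En(\rho_0)$ and $\beta\En(\gamma)$ are at most $Cn$. With $\mu=\rho_K+\tau+\gamma$ we thus have $\sqrt\beta\|\mu\|_1\le C(n+1)$ and
$$
\beta\En(\rho_K+\tau-\rho_0)\ge(1-20\kappa)\beta\En(\rho_K+\tau)-Cn,\qquad\beta\En(\mu)\le2\beta\En(\rho_K+\tau)+Cn .
$$
We integrate \eqref{ratio} with respect to $d\PP(\bar\omega)$ over the configurations which avoid $K$. By Lemma~\ref{conc}, the result is at most $C^{n+1}e^{\beta R}$, where
$$
R=(1-\vt)\En(\rho_K)+\En(\tau)-(1-60\kappa)\En(\rho_K+\tau).
$$

Let $\tau'=\tau/\vt$. Since $\En$ is a nonnegative quadratic form,
$$
\En(\rho_K+\tau)-\En(\tau)-(1-\vt)\En(\rho_K)=\vt\big(\En(\rho_K+\tau')-\En(\tau')\big)
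$$
and $\En(\rho_K+\tau)\le2\En(\rho_K+\tau')+2\En(\tau')$. Recalling that $120\kappa=\alpha\vt$, we obtain
$$
\beta R\le-(1-\alpha)\vt\beta\,\En(\rho_K+\tau')+(1+\alpha)\vt\beta\,\En(\tau').
$$
We apply Lemma~\ref{energy} with $\beta'=\vt\beta$, $t'=t/\vt$ and $s=\beta t^2/\vt\le\beta_0/4$. As $\vt\beta\En(\tau')\le s\log|a-b|+C$, this yields
$$
\beta R\le-(1-6\alpha)\frac{\beta_0}2\LL(K)+7\alpha s\log|a-b|+C(n+1),
$$
and we conclude with \eqref{alpha}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume first that $\Sigma\le\kappa$. The bound on $n(\omega_0)$ and \eqref{var} follow from Lemma~\ref{conc}, since $4\kappa\le\delta$. By (H2), the integral of $C^{n(s)}$ over the excited states is at most $C\e$ when $C\e\le1$. Thus Lemma~\ref{peierls} with $\psi=1$ and Lemma~\ref{entropy} give the upper bound in \eqref{test}, if $\e$ is small. The lower bound follows from Jensen's inequality and the periodicity of $\EE\rho_\omega$.

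Next we take $a=b=0$. In the same way we get
\begin{equation}\label{tail}
\EE\Big[\mathbf 1_{\{n\ge1\}}\big((2M)^ne^{\LL(K)}\big)^{3\alpha}\Big]\le C\e .
\end{equation}
Suppose that $x\in G_j$ and $|x|\le\ell_{j+1}$. The sets $K_j\cap S(\omega)$ form a cleaning of $S(\omega)$, so $x\in K_j$ by Lemma~\ref{greedy}, and then $x\in K^*$ by \eqref{far}. In particular $n\ge1$. If $j\ge1$, we must moreover have $\diam K>\ell_{j-1}$ or $n>2^{j-1}$. Otherwise, by \eqref{far}, $K^*$ could be removed from $K_{j-1}\cap S(\omega)$ at step $j-1$, and Lemma~\ref{greedy} would give $x\notin G_j$. In both cases $\ell_{j-1}\le(2M)^ne^{\LL(K)}$, by Lemma~\ref{entropy} or because $\ell_{j-1}\le M^{2^{j-1}}$. Therefore \eqref{tail} implies
\begin{equation}\label{pj}
p_j\le C\e\,\ell_j^{-2\alpha}\quad\text{for all }j\ge0 .
\end{equation}
For $\e$ small we have shown that $\Sigma\le\kappa$ implies $\Sigma\le\kappa/2$.

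To remove the assumption we multiply $\nu$ by $z\in[0,1]$ on the excited states, which preserves the hypotheses. For a fixed $L$, the density $\Phi e^{-\beta\En(\rho_\omega)}$ is bounded, by (H1) and (H3). Moreover $\Sigma$ is the expectation of a variable bounded by a constant times $2^m$, where $m$ is the total mass of $\omega$, since $G_{j+1}=\varnothing$ as soon as $\ell_j\ge L$ and $2^j\ge m$. Hence $\Sigma$ is the quotient of two polynomials in $z$, with a positive denominator. It vanishes at $z=0$ and takes no value in $(\kappa/2,\kappa]$, so $\Sigma\le\kappa/2$ at $z=1$.
\end{proof}

\begin{rem}
Estimate \eqref{pj} expresses the binding of the charges. The excited sites split into isolated neutral clusters and, uniformly in $L$, those of level at least $j$ have $\ell_{j+1}$-neighbourhoods covering on average a fraction $O(\ell_j^{-2\alpha})$ of the sites.
\end{rem}

\section{Examples of insulating gases}

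Let $Q$ be the Voronoi cell of the origin in $\Lambda$, and $d=\dist(\cdot,\Lambda)$. By Newton's theorem $g=\bar g+u-c_L$, where $c_L$ is a bounded constant. The function $u\ge0$ is independent of $L$, vanishes for $|x|\ge1/4$, and satisfies $e^{-u(x)}\le C|x|$.

In the examples below, $\rho_\omega$ is $\sum q_i\chi_{x_i}$ up to a fixed periodic function, so \eqref{test} is the same as \eqref{ins2}. To deduce \eqref{ins1}, let $f_L=f(\cdot/L)$ and apply \eqref{var} to $\tilde f=2f_L-\chi*f_L$. Then $\|\nabla\tilde f\|^2$ tends to $\int|\nabla f|^2$ and $\chi*\tilde f-f_L=O(L^{-4})$. The error is negligible because the number of particles is $O(L^2)$ in $L^2(\PP)$. It will thus be enough to check (H1)--(H3).

\begin{thm}\label{ocp}
Let $\delta\in(0,1)$ and $c_1\ge1$.
\begin{itemize}
\item[i)] For any $\beta_0>4$ there is $\lambda_0$ such that if $\lambda\ge\lambda_0$ and $\lambda d^2\le V\le c_1\lambda d^2$, then the Coulomb gas in the potential $V$ is a $\delta$-insulator for every $\beta\ge\beta_0$, with $t_0=\frac12\sqrt{\beta_0/\beta}$.
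\item[ii)] Assume $\Lambda$ is triangular. For any $h>0$ there is $\lambda_0$ such that if $\lambda\ge\lambda_0$ and $\min(\lambda d^2,h)\le V\le c_1\lambda d^2$, then the gas is a $\delta$-insulator for every large enough $\beta$.
\end{itemize}
\end{thm}

For $c_1=2$ and $\lambda$ large, there are smooth functions as in ii) which do not exceed $2h$. Part ii) relies on the following result, which is the periodic case of the main theorem of \cite{OAI}; see also \cite[Theorem 2.4 and Remark 2.5]{MS}.

\begin{th*}[\cite{OAI}]
If $\Lambda$ is triangular, the configuration $\Lambda_L$ minimizes $H_0$ among all configurations of $N$ points in $\T$.
\end{th*}

\begin{proof}[Proof of Theorem~\ref{ocp}]
Let $\rho=\sum_i\chi_{x_i}-\sum_p\chi_p$ and $V_0(x)=\sum_p(\bar g(x-p)-\bar g(p))$. The function $V_0$ is smooth, even, $\Lambda$-periodic and independent of $L$, hence $|V_0|\le C_2d^2$. Expanding $\En(\rho)$ we find
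\begin{equation}\label{split}
H_0-H_0(\Lambda_L)=\En(\rho)+\sum_iV_0(x_i)+\sum_{i<j}u(x_i-x_j).
\end{equation}
In case i) we take $\vt=1$. In case ii) we take $\vt=\min(1,h/2C_2)$, $\beta_0=5$ and $\beta\ge5/\vt$. In both cases $\vt|V_0|\le V/2$ when $\lambda$ is large. Let $\e<1$ be given by Theorem~\ref{main}.

A state is a $k$-tuple of points of $Q$, $k\ge0$, with density $\sum_{i\le k}\chi_{x_i}-\chi$. Let $C_1\ge8$ bound $\chi$ and $|\nabla\chi|$. The state is quiet if $k=1$ and $C_1\sqrt\beta|x_1|\le\e$. The other states have mass $\lceil C_1\sqrt\beta|x_1|\rceil$ if $k=1$, and $(k+1)\lceil C_1\sqrt\beta\rceil$ if $k\ne1$. On quiet states we let $d\nu=I^{-1}e^{-\beta(V+V_0)}dx$, where $I$ makes this a probability measure. On excited states we let
$$
d\nu=\frac{y^{k-1}}{k!\,I^k}\exp\Big(-\beta\sum_i(V+\vt V_0)(x_i)-\vt\beta\sum_{i<j}u(x_i-x_j)\Big)dx_1\cdots dx_k .
$$
The parameter $y>0$ is free, since there are as many particles as cells. Finally
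$$
\log\Phi=-(1-\vt)\beta\Big(\sum_iV_0(x_i)+\sum_{i<j}u(x_i-x_j)\Big)-\vt\beta\sideset{}{'}\sum_{i<j}u(x_i-x_j),
$$
where the sums run over the particles of the excited cells, and the last one over pairs in different cells. A quiet particle is at distance more than $1/4$ from all the others, so by \eqref{split} this cell model is the Coulomb gas in the potential $V$.

Hypothesis (H1) is clear, and so is (H3) when $\vt=1$. In case ii) we move the quiet particles to their sites. Then (H3) follows from $u\ge0$ and the fact that \eqref{split} is nonnegative.

It remains to bound the integral in (H2). For $\lambda$ large the disc $|x|^2\le1/\beta\lambda$ is quiet, so $I\ge c/\beta\lambda$. The measure $\nu_1=I^{-1}e^{-\beta V/2}dx$ on $Q$ is then bounded by $C$ times the law of $G/\sqrt{\beta\lambda}$, with $G$ a standard Gaussian vector, plus a measure of mass $\eta$. Here $\eta=0$ in case i) and $\eta=C\beta\lambda e^{-\beta h/2}$ in case ii); we may assume $\eta\le1$. Let $D=\e^{-\lceil C_1\sqrt\beta\rceil}$ and $y=3D$. The empty state contributes $1/3$. The excited states with $k=1$ contribute at most
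\begin{equation}\label{one}
C\,\EE\Big[\e^{-1-C_1|G|/\sqrt\lambda}\,\mathbf 1_{\{C_1|G|>\e\sqrt\lambda\}}\Big]+D\eta .
\end{equation}
For $k\ge2$ we keep the repulsion of $\lfloor k/2\rfloor\ge k/3$ disjoint pairs. From $e^{-u(x)}\le\min(1,C|x|)$ and the moments of the Gaussian law, each pair gives a factor
$$
\varpi=\iint e^{-\vt\beta u(x-x')}d\nu_1d\nu_1\le C(C/\lambda)^{\vt\beta/2}+C\eta .
$$
If $\varpi\le1$, these states thus contribute at most $C\sum_{k\ge2}(3D^2\varpi^{1/3})^k$. Now $\log D=O(\sqrt\beta)$. Hence the first term of \eqref{one} and $D^6(C/\lambda)^{\vt\beta/2}$ tend to zero as $\lambda\to\infty$, uniformly in $\beta\ge\beta_0/\vt$. Once $\lambda$ is fixed, $D^6\eta$ is zero or tends to zero as $\beta\to\infty$. This proves (H2).
\end{proof}

We turn to gases with charges of both signs and no background. There are finitely many species, each with an integer charge and an activity. The energy is $\sum_{i<j}(q_iq_jg+w_{ij})(x_i-x_j)$, where $w_{ij}$ depends only on the two species and has finite range. Choosing the unit of length, we assume that the range is at most $1/4$. We also assume stability: for some $B$ and any $k$ particles,
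\begin{equation}\label{stab}
\sum_{i<j}(q_iq_ju+w_{ij})(x_i-x_j)\ge-Bk .
\end{equation}
This holds for hard discs, since each one then interacts through $u$ with a bounded number of others, at distances bounded from below. The gas is the grand-canonical Gibbs measure on $\T$, restricted to neutral configurations.

\begin{thm}\label{discs}
For any $\beta_0>4$ and $\delta\in(0,1)$ there is $\mu_0$ such that if $\beta\ge\beta_0$ and all the activities are at most $e^{-\beta\mu_0}$, then the gas is a $\delta$-insulator, with $t_0=\frac12\sqrt{\beta_0/\beta}$.
\end{thm}

\begin{proof}
For a neutral configuration and $\rho=\sum q_i\chi_{x_i}$, the energy is
$$
\En(\rho)+\sum_{i<j}(q_iq_ju+w_{ij})(x_i-x_j)-\frac12(\bar g(0)-c_L)\sum_iq_i^2 .
$$
A state is a finite configuration in $Q$, and its mass is $\lceil C\sqrt\beta\rceil$ times the number of its particles. Only the empty state is quiet. We take $\vt=1$, and $-\beta^{-1}\log\Phi$ equal to the left-hand side of \eqref{stab} plus $Bk$, so that $\Phi\le1$. Then $\nu$ is the unnormalized Poisson measure on $Q$, with activities at most $e^{\beta(C-\mu_0)}$. The integral in (H2) is at most $\exp\big(Ce^{\beta(C-\mu_0)}\e^{-\lceil C\sqrt\beta\rceil}\big)-1$, which is less than $1$ for all $\beta\ge\beta_0$ if $\mu_0$ is large.
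\end{proof}

\section{A conducting case}

The following fact was found by Cornu, Jancovici and Blum \cite{CJB} for the infinite system. We give a proof on the torus, so that the two phases are established for the same measures.

\begin{pro}\label{two}
At $\beta=2$ the Coulomb gas screens perfectly, for any bounded periodic potential $V$.
\end{pro}

\begin{proof}
We identify $\R^2$ with $\C$ and let $e_w(z)=e^{2\pi i\,\mathrm{Im}(\bar wz)}$. The characters of $\C/\Lambda$ are the functions $e_k$, $k\in\Lambda$, and $\frac1{4\pi}\int|\nabla e_k|^2=\pi|k|^2$. Let $\sigma$ be the modified Weierstrass function. It is entire, has simple zeros on $\Lambda$, and satisfies $\sigma(z+p)=\pm e^{\pi\bar pz+\pi|p|^2/2}\sigma(z)$ for $p\in\Lambda$. We set
$$
v_w(z)=\sigma(z-w)\,e^{\pi\bar zw-\pi|z|^2/2-V(z)},\qquad\psi_w=e_wv_w .
$$
The products $v_w\bar v_{w'}$ are $\Lambda$-periodic in $z$, the map $w\mapsto v_w$ is holomorphic, and $\log\|v_w\|_Q^2-\pi|w|^2$ is $\Lambda$-periodic in $w$.

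Fix $w_0$ and let $w$ run over $w_0+L^{-1}\Lambda$ modulo $\Lambda$. The $N$ functions $\psi_w$ are orthogonal on $\T$. Up to the factor $e^{-\pi|z|^2/2-V}$, they form a basis of theta functions of order $N$ for the lattice $L\Lambda$. The Frobenius determinant formula gives
$$
|\det(\psi_w(z_i))|^2=c(w_0)\,e^{-2H}\,e^{-2g(\sum z_i-Nw_0-z_*)}
$$
for some fixed $z_*$. The average of the last factor over $w_0$ is constant. The gas is therefore a mixture of the determinantal processes associated with the projections onto the spans of these families.

Each of these processes is invariant under $\Lambda_L$. For finitely many $k\neq0$ and $L$ large, the sums $\sum_ie_k(z_i/L)$ are thus centered and uncorrelated. Since $e_{k/L}\psi_w$ is orthogonal to all the basis elements but $\psi_{w+k/L}$, the variance of such a sum is
$$
\sum_w\Big(1-\frac{|\langle v_w,v_{w+k/L}\rangle_Q|^2}{\|v_w\|_Q^2\|v_{w+k/L}\|_Q^2}\Big)=\frac{|k|^2}{L^2}\sum_w\frac14\triangle_w\log\|v_w\|_Q^2+O(L^{-1}),
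$$
by holomorphy. The Riemann sum tends to $\pi|k|^2$, uniformly in $w_0$, because the Laplacian of a periodic function has mean zero. This is \eqref{cond}.
\end{proof}

\begin{rem}
In Theorem~\ref{ocp} the wells are narrow in order that the quiet particles be only slightly polarizable, as (H1) requires. We expect every potential with a nondegenerate global minimum exactly on the triangular lattice to give an insulator at low temperature, with a large dielectric constant if the wells are shallow and wide. Our proof does not cover this case, and it says nothing about the range $2<\beta\le4$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BB} R. Bauerschmidt, T. Bodineau, A very simple proof of the LSI for high temperature spin systems, {\em J. Funct. Anal.} 276 (2019).

\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, {\em Adv. Theor. Math. Phys.} 23 (2019).

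\bibitem{BL} J. Boursier, T. Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.

\bibitem{BS} J. Boursier, S. Serfaty, Multipole and Berezinskii--Kosterlitz--Thouless transitions in the two-component plasma, arXiv:2509.09449.

\bibitem{BrL} H. J. Brascamp, E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, {\em J. Funct. Anal.} 22 (1976).

\bibitem{CHP} J. Cl\'erouin, J.-P. Hansen, B. Piller, Two-dimensional classical electron gas in a periodic field: delocalization and dielectric-plasma transition, {\em Phys. Rev. A} 36 (1987).

\bibitem{CJB} F. Cornu, B. Jancovici, L. Blum, The two-dimensional one-component plasma in a doubly periodic background: exact results, {\em J. Stat. Phys.} 50 (1988).

\bibitem{DH} J. Dimock, T. R. Hurd, Sine-Gordon revisited, {\em Ann. Henri Poincar\'e} 1 (2000).

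\bibitem{DRS} B. Durand, A. Romashchenko, A. Shen, Fixed-point tile sets and their applications, {\em J. Comput. System Sci.} 78 (2012).

\bibitem{Fa} P. Falco, Kosterlitz--Thouless transition line for the two dimensional Coulomb gas, {\em Comm. Math. Phys.} 312 (2012).

\bibitem{FS} J. Fr\"ohlich, T. Spencer, The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, {\em Comm. Math. Phys.} 81 (1981).

\bibitem{GS} Y. Ge, E. Sandier, On lattices with finite Coulombian interaction energy in the plane, arXiv:1307.2621.

\bibitem{Gi} J. Ginibre, General formulation of Griffiths' inequalities, {\em Comm. Math. Phys.} 16 (1970).

\bibitem{KT} J. M. Kosterlitz, D. J. Thouless, Ordering, metastability and phase transitions in two-dimensional systems, {\em J. Phys. C} 6 (1973).

\bibitem{LS} T. Lebl\'e, S. Serfaty, Fluctuations of two dimensional Coulomb gases, {\em Geom. Funct. Anal.} 28 (2018).

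\bibitem{MK} D. H. U. Marchetti, A. Klein, Power-law falloff in two-dimensional Coulomb gases at inverse temperature $\beta>8\pi$, {\em J. Stat. Phys.} 64 (1991).

\bibitem{MS} C. B. Muratov, T. M. Simon, Rigidity of the Abrikosov lattice, arXiv:2612.10083.

\bibitem{OAI} OpenAI, Triangular minimality for planar Coulomb renormalized energy, preprint (2026), github.com/openai/math.

\bibitem{SS} E. Sandier, S. Serfaty, From the Ginzburg--Landau model to vortex lattice problems, {\em Comm. Math. Phys.} 313 (2012).

\bibitem{Sh} S. Sheffield, {\em Random surfaces}, Ast\'erisque 304 (2005).

\end{thebibliography}

\end{document}
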